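# Bilinear forms with the roots of a polynomial congruence of arbitrary degree

Claude

*Autonomous unpublished manuscript*

## § 1. Introduction.

Let $f\in\mathbb Z[X]$ be an irreducible polynomial of degree $d\geqslant 2$ with leading coefficient $f_d>0$. Denote by $\mathcal R(n)$ the set of integers $0\leqslant\nu<n$ with $f(\nu)\equiv0\pmod n$, and by $\rho(n)$ its cardinality. Writing $e(u)=e^{2\pi iu}$, we put
$$
S(h;n)=\sum_{\nu\in\mathcal R(n)}e\Bigl(\frac{h\nu}{n}\Bigr),\qquad 
E(x;n)=\#\{1\leqslant s\leqslant x:\ n\mid f(s)\}-\frac{\rho(n)}{n}\,x .
$$
In 1964, C. Hooley [9] proved that the fractions $\nu/n$ are uniformly distributed modulo 1. For fixed $h\neq0$, his estimate gives
$$
\sum_{n\leqslant x}S(h;n)\ll x(\ln x)^{-\delta_d+\varepsilon},\qquad \delta_d=\frac{d-\sqrt d}{d!}.\tag{1}
$$
E. Kowalski and K. Soundararajan [12] traced this phenomenon to the Chinese remainder theorem. They also treated moduli with $k$ prime factors, where $k\to\infty$. Both arguments need moduli with many roots. They do not apply to products of two primes, which have at most $d^2$ roots.

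The trivial bound $|E(x;n)|\leqslant\rho(n)$ gives the sequence $f(s)$, $s\leqslant x$, the level of distribution $x^{1-\varepsilon}$. If $\rho(p)<p$ for all primes $p$, this leads to the classical inequality (see [6, Ch. 5])
$$
\#\{s\leqslant x:\ f(s)\text{ is prime}\}\leqslant(2+o(1))\,\mathfrak S\,\frac{x}{\ln x},\qquad 
\mathfrak S=\prod_p\frac{1-\rho(p)/p}{1-1/p}.\tag{2}
$$
The right-hand side is $2d$ times the value predicted by the Bateman–Horn conjecture.

Much more is known for $d=2$. The sum (1) admits a power saving [8], and the roots are uniformly distributed to prime moduli [4], [19]. Moreover, H. Iwaniec [10] estimated bilinear forms in $E(x;mn)$ for $f=X^2+1$ up to the level $x^{16/15-\varepsilon}$, and R. Lemke Oliver [14] extended this to other quadratic polynomials.

For $d\geqslant3$, power savings have been obtained for specially constructed moduli, in connection with the largest prime factor of $f(s)$. This was done by D. R. Heath-Brown [7] for $X^3+2$, by I. Ermoshin [5] for monic cubics, and by C. Dartyge and J. Maynard [3] for certain quartics. Recently Y. Lee [13] showed, for every $f$, that $f(s)$ has a prime factor exceeding $s^{1+c}$ for a positive proportion of $s$. (He reports an independent proof by X. Hu, which we have not seen.)

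Lee's paper is the closest to ours. He bounds the sum of $S(h;pQ)$ over primes $p\approx T^d$ and over products $Q$ of $d(d-1)+2$ primes of size about $T^{1/2}$. Two requirements dictate this shape. First, $Q$ is split into residue classes modulo a determinant of size up to $T^{d(d-1)/2}$, so $Q$ has to be larger than that. Second, the prime factors of $Q$ have to be smaller than $T$. An unrestricted variable cannot meet both requirements.

Here we remove the first requirement. This gives a bilinear estimate with arbitrary coefficients in every degree.

**Theorem 1.** *Fix $0<\eta<1/(2d)$ and $A\geqslant1$. There exists $\delta=\delta(d,\eta,A)>0$ such that*
$$
W=\sum_{n\leqslant N}\ \max_{|z|\leqslant N^A}\Bigl|\sum_{\substack{m\leqslant M\\ (m,n)=1}}a_m\,S(h;mn)\,e\Bigl(\frac zm\Bigr)\Bigr|\ll MN^{1-\delta}
$$
*whenever $N^\eta\leqslant M\leqslant N^{1/d-\eta}$, $0<|h|\leqslant N^A$ and $|a_m|\leqslant1$.*

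It follows that every irreducible polynomial of degree at least two has a level of distribution greater than $x$, in the bilinear form used by the linear sieve.

**Theorem 2.** *There exists $\delta=\delta(d)>0$ such that, for $M=x^{1/(d+2)}$, $N=x^{1+\delta}/M$ and any $|a_m|,|b_n|\leqslant1$,*
$$
\sum_{m\leqslant M}\sum_{n\leqslant N}a_mb_nE(x;mn)\ll x^{1-\delta}.
$$

**Corollary.** *Suppose that $\rho(p)<p$ for all $p$, and let $\delta$ be as in Theorem 2. Then the constant $2$ in (2) can be replaced by $2/(1+\delta)$. Moreover, for large $x$ there are $\gg x/\ln x$ integers $s\leqslant x$ such that $f(s)$ has no prime factor less than $x^{1/2+\delta/4}$.*

The same method replaces the exponent $\delta_d$ in (1) by $1$ and settles the case of two prime factors. For a set $\mathcal K$ of positive integers and an interval $I\subseteq[0,1)$, let $Z_{\mathcal K}(x;I)$ count the pairs $(n,\nu)$ with $n\in\mathcal K$, $n\leqslant x$, $\nu\in\mathcal R(n)$ and $\nu/n\in I$. Put $Z_{\mathcal K}(x)=Z_{\mathcal K}(x;[0,1))$.

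**Theorem 3.** *The following relations hold as $x\to+\infty$, uniformly in $I$ and in $0<|h|\leqslant x$.*

(a) *If $\mathcal K$ is the set of all positive integers, then*
$$
Z_{\mathcal K}(x;I)=|I|\,Z_{\mathcal K}(x)+O\Bigl(\frac{x\ln\ln x}{\ln x}\Bigr),\qquad 
\sum_{n\leqslant x}S(h;n)\ll\frac{x\ln\ln x}{\ln x}.
$$

(b) *If $\mathcal K$ is the set of products of two distinct primes, then*
$$
\frac{Z_{\mathcal K}(x;I)}{Z_{\mathcal K}(x)}=|I|+O\Bigl(\frac{\ln\ln\ln x}{\ln\ln x}\Bigr).
$$

**Remark.** The exponents $\delta$ are effective but very small. We prove nothing about prime moduli. These carry about $x/\ln x$ of the fractions, so the error in (a) is within a factor $\ln\ln x$ of their total number.

Below, $p$ is a prime and $\bar n$ is the inverse of $n$ modulo the relevant denominator. The number $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $f,\eta,A,\varepsilon$, and the parameters $N$ and $x$ are taken to be large.

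## § 2. Auxiliary assertions.

**Lemma 1.** *The function $\rho$ is multiplicative, $\rho(p)\leqslant d$ and $\rho(p^\alpha)\ll1$, so that $\rho(n)\ll n^\varepsilon$. Further,*
$$
\sum_{p\leqslant x}\rho(p)\sim\frac{x}{\ln x},\qquad \sum_{p\leqslant x}\frac{\rho(p)}p=\ln\ln x+c_f+O\Bigl(\frac1{\ln x}\Bigr).
$$
*Uniformly for multiplicative functions $g$ with $0\leqslant g\leqslant\rho$, one has*
$$
\sum_{n\leqslant x}g(n)\ll\frac{x}{\ln x}\exp\Bigl(\sum_{p\leqslant x}\frac{g(p)}p\Bigr).
$$
*In particular, $\sum_{n\leqslant x}\rho(n)\ll x$.*

The bound for $\rho(p^\alpha)$ is due to Nagell [17]. The sums over primes follow from the prime ideal theorem. The last estimate follows from [18, Theorem III.3.5].

**Lemma 2.** *Let $H\geqslant1$ be an integer and let $\psi(u)=1/2-\{u\}$.*

1) *There are coefficients $\lambda_h\ll1/|h|$ and $\lambda_h'\ll1/H$ such that, for all real $u$,*
$$
\Bigl|\psi(u)-\sum_{0<|h|\leqslant H}\lambda_he(hu)\Bigr|\leqslant\sum_{|h|\leqslant H}\lambda'_he(hu).
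$$

2) *For any points $u_1,\dots,u_Z\in[0,1)$ and any interval $I\subseteq[0,1)$,*
$$
\#\{j:u_j\in I\}-|I|Z\ll\frac ZH+\sum_{h=1}^H\frac1h\Bigl|\sum_{j=1}^Ze(hu_j)\Bigr|.
$$

These are the inequalities of Vaaler and of Erdős–Turán; see [16, Ch. 1].

**Lemma 3.** *Suppose that $\rho(p)<p$ for all $p$. Let $J(x,Y)$ be the number of $1\leqslant s\leqslant x$ for which $f(s)$ has no prime factor less than $Y$, and let $\mathcal V(Y)=\prod_{p<Y}(1-\rho(p)/p)$. Let $0<\varepsilon<1/8$, $M,N>1$, $Y\geqslant2$, and suppose that $u=\ln(MN)/\ln Y$ lies in $[2,3]$. Then*
$$
x\mathcal V(Y)\Bigl(\frac{2e^\gamma\ln(u-1)}u-\mathcal E\Bigr)-B^-\leqslant J(x,Y)\leqslant x\mathcal V(Y)\Bigl(\frac{2e^\gamma}u+\mathcal E\Bigr)+B^+ .
$$
*Here $\gamma$ is Euler's constant, and $\mathcal E\ll\varepsilon+\varepsilon^{-8}(\ln MN)^{-1/3}$ with a constant depending only on $f$. Each of $B^\pm$ is a sum of at most $\exp(8\varepsilon^{-3})$ forms $\sum_{m<M}\sum_{n<N}a_mb_nE(x;mn)$ with $|a_m|,|b_n|\leqslant1$.*

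This is Theorem 1 of Iwaniec [11] for the sequence $|f(s)|$. Its hypotheses follow from Lemma 1.

**Lemma 4.** *For any $Q\geqslant1$, the number of integers $n\leqslant X$ composed of primes dividing $Q$ is $O_\varepsilon((QX)^\varepsilon)$.*

Indeed, this number is at most $X^\varepsilon\prod_{p\mid Q}(1-p^{-\varepsilon})^{-1}$.

The next lemma is a form of the $q$-analogue of van der Corput's method. It follows Heath-Brown [7]; compare [13, Lemmas 3.3 and 3.4].

**Lemma 5.** *Let $1\leqslant H\leqslant T$, with $H$ an integer, and let $r\leqslant T$ be squarefree. For each $p\mid r$, let $U_p,V_p\in\mathbb F_p[t]$ satisfy $U_p\neq0$ and $\deg U_p<\deg V_p\leqslant d$. Put*
$$
\Phi(t)=\prod_{p\mid r}e\Bigl(\frac{U_p(t)\overline{V_p(t)}}p\Bigr),
$$
*where a factor is taken to be zero if $V_p(t)=0$ in $\mathbb F_p$. Let $w_1,\dots,w_k$ be functions on $\mathbb Z$, bounded by $1$, with periods $m_1,\dots,m_k\leqslant T/H$ coprime to $r$. Then*
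$$
\sum_{|t|\leqslant T}\Phi(t)w_1(t)\cdots w_k(t)\ll_{d,k}T\bigl(H^{-1}+r^{-1/3}\bigr)^{1/2^k}.
$$

**Proof.** Write $\Delta_b\phi(t)=\phi(t+b)\overline{\phi(t)}$. Suppose that $\phi$ is supported in $[-T,T]$, that $|w|\leqslant1$, and that $w$ has period $m\leqslant T/H$. Then
$$
H\sum_tw(t)\phi(t)=\sum_{|t|\leqslant2T}w(t)\sum_{s=1}^H\phi(t+sm).
$$
Hence, by Cauchy's inequality,
$$
\Bigl|\frac1T\sum_tw(t)\phi(t)\Bigr|^2\ll\frac1H\sum_{|s|<H}\Bigl|\frac1T\sum_t\Delta_{sm}\phi(t)\Bigr|.
$$
The operator $\Delta_b$ respects products and preserves periods. We may therefore remove $w_1,\dots,w_k$ one after another, using Cauchy's inequality to move each square inside the previous averages. If $\Sigma$ is the sum in the lemma, this gives
$$
\Bigl|\frac\Sigma T\Bigr|^{2^k}\ll\frac1{H^k}\sum_{|s_1|,\dots,|s_k|<H}\Bigl|\frac1T\sum_{t\in I_{\mathbf s}}\Phi_{\mathbf s}(t)\Bigr|,\qquad 
\Phi_{\mathbf s}=\Delta_{s_1m_1}\cdots\Delta_{s_km_k}\Phi,\tag{3}
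$$
for some intervals $I_{\mathbf s}\subseteq[-T,T]$. The terms with $s_1\cdots s_k=0$ contribute $O(1/H)$.

For the other terms, completion of the sum yields
$$
\sum_{t\in I_{\mathbf s}}\Phi_{\mathbf s}(t)\ll\frac Tr\ln(2r)\,\max_b\Bigl|\sum_{t\bmod r}\Phi_{\mathbf s}(t)e\Bigl(\frac{bt}r\Bigr)\Bigr|.
$$
The complete sum is a product of sums modulo the primes $p\mid r$. Suppose that $p\nmid s_1\cdots s_k$ and $p>2^kd+1$.

A non-zero rational function over $\mathbb F_p$ which vanishes at infinity has a finite pole. If it has fewer than $p$ poles, it cannot be invariant under a translation by a non-zero element of $\mathbb F_p$. By induction, the $k$-fold difference $\Theta$ of $U_p/V_p$ with steps $s_1m_1,\dots,s_km_k$ is non-zero, vanishes at infinity, and has a denominator of degree at most $2^kd$. Thus $\Theta(t)+b't$ is non-constant and of degree less than $p$, for every $b'$. By Weil's bound (see [1]), the sum modulo $p$ is $O_{d,k}(\sqrt p)$. The at most $2^kd$ omitted values of $t$ do not affect this.

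For the remaining primes we use the trivial bound $p$. So the complete sum is $\ll r^{1/2+\varepsilon}(r,s_1)\cdots(r,s_k)$. Since $\sum_{0<|s|<H}(r,s)\ll Hr^\varepsilon$, the right-hand side of (3) is $O(H^{-1}+r^{-1/3})$. $\square$

## § 3. Sums with an unknown linear phase.

The following lemma is the main new step. The point $\mathbf z$ in it may depend on $t$ in any way, and it may be much larger than $M$. We raise the sum to a high power and group the terms whose frequencies are close, as in Vinogradov's method and in the work of Bombieri and Iwaniec [2].

Call a finite family $(m_i,a_i)_{i\in\mathcal I}$ of positive integers $m_i\leqslant M$ and complex numbers $a_i$ *normalized* if
$$
\sum_{i:\ m_i=m}|a_i|\leqslant1\quad\text{for every }m.
$$

**Lemma 6.** *Fix $0<\eta<1/2$ and $A\geqslant1$. Let $T\geqslant2$ and $T^\eta\leqslant M\leqslant T^{1-\eta}$, and let $Q\leqslant T^A$ be a positive integer. Let $V\in\mathbb Z[t]$ have degree $d$ and a leading coefficient composed of primes dividing $Q$. Let $(m_i,a_i)$ be a normalized family. For each $i$, let $\mathbf y_i\in[0,1]^3$, and let $U_i\in\mathbb Z[t]$ be a polynomial of degree less than $d$ which is non-zero modulo every prime $p\mid m_i$, $p\nmid Q$. Put*
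$$
g_i(t)=e\Bigl(\frac{U_i(t)\overline{V(t)}}{m_i}\Bigr)\ \text{ if }(V(t),m_i)=1,\qquad g_i(t)=0\ \text{ otherwise}.
$$
*Then, for some $\delta=\delta(\eta,A)\in(0,1)$,*
$$
\sum_{|t|\leqslant T}\ \max_{\mathbf z\in[-T^A,T^A]^3}\Bigl|\sum_ia_ig_i(t)e(\mathbf z\cdot\mathbf y_i)\Bigr|\ll_{d,\eta,A}MT^{1-\delta}.
$$

**Proof.** Let $\Sigma(t)$ be the inner sum at a point $\mathbf z_t$ where the maximum is attained. Put
$$
l=\Bigl\lceil\frac{6A+12}{\eta}\Bigr\rceil,\qquad \sigma=\frac{\eta}{12\cdot4^l}.
$$
For $\mathbf i=(i_1,\dots,i_l)$, let $a_{\mathbf i}$ and $g_{\mathbf i}$ be the products of the $a_{i_s}$ and of the $g_{i_s}$, and let $\mathbf y_{\mathbf i}$ be the sum of the $\mathbf y_{i_s}$. Then
$$
\Sigma(t)^l=\sum_{\mathbf i}a_{\mathbf i}g_{\mathbf i}(t)e(\mathbf z_t\cdot\mathbf y_{\mathbf i}),\qquad \sum_{\mathbf i}|a_{\mathbf i}|\leqslant M^l .
$$
Cover $[0,l]^3$ by $K\ll T^{3A+3}$ disjoint cubes $C$ of side $T^{-A-1}$. Inside one cube the factor $e(\mathbf z_t\cdot\mathbf y)$ varies by $O(1/T)$. Therefore
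$$
|\Sigma(t)|^l\leqslant\sum_C|\Sigma_C(t)|+O\Bigl(\frac{M^l}T\Bigr),\qquad 
\Sigma_C(t)=\sum_{\mathbf i:\ \mathbf y_{\mathbf i}\in C}a_{\mathbf i}g_{\mathbf i}(t).\tag{4}
$$
The sums $\Sigma_C(t)$ no longer involve $\mathbf z_t$. By Cauchy's inequality,
$$
\Bigl(\sum_{|t|\leqslant T}|\Sigma_C(t)|\Bigr)^2\ll T\sum_{\mathbf y_{\mathbf i},\,\mathbf y_{\mathbf i'}\in C}|a_{\mathbf i}a_{\mathbf i'}|\,\Bigl|\sum_{|t|\leqslant T}g_{\mathbf i}(t)\overline{g_{\mathbf i'}(t)}\Bigr|.\tag{5}
$$

Let $n_1,\dots,n_{2l}$ be the moduli $m_i$ occurring in the pair $(\mathbf i,\mathbf i')$. Write their product as $\Pi=\Pi_1\Pi_2\Pi_3$. Here $\Pi_1$ is the largest divisor of $\Pi$ composed of primes dividing $Q$, and $\Pi_3$ is the product of the primes $p\nmid Q$ with $p\,\|\,\Pi$. The remaining factor $\Pi_2$ is squarefull. Put $r_s=(n_s,\Pi_3)$, so that $\Pi_3=r_1\cdots r_{2l}$. We call the pair *good* if $r_s\geqslant M^{1/2}$ for some $s$, and *bad* otherwise.

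Consider a good pair and put $r=r_s\geqslant M^{1/2}$. This number is squarefree. It is coprime to $Q$, to $n_s/r$, and to the other $2l-1$ moduli. By the Chinese remainder theorem, $g_{\mathbf i}\overline{g_{\mathbf i'}}$ is the product of a function $\Phi$ as in Lemma 5 and of $2l$ functions bounded by $1$, whose periods are at most $M$ and coprime to $r$. Lemma 5 with $k=2l$ and $H=\lfloor T^\eta\rfloor$ gives
$$
\sum_{|t|\leqslant T}g_{\mathbf i}(t)\overline{g_{\mathbf i'}(t)}\ll T\bigl(T^{-\eta}+T^{-\eta/6}\bigr)^{1/4^l}\ll T^{1-2\sigma}.\tag{6}
$$

For a bad pair we have $\Pi_3<M^l$. By Lemma 4, there are $O(T^\varepsilon)$ possible values of $\Pi_1$. Given $\Pi_3$, there are $O(M^l\Pi_3^{-1/2})$ squarefull numbers $\Pi_2\leqslant M^{2l}/\Pi_3$. So $\Pi$ takes $O(M^{3l/2}T^\varepsilon)$ values, and each of them has $O(T^\varepsilon)$ factorizations $n_1\cdots n_{2l}$. Since the family is normalized, the sum $b$ of $|a_{\mathbf i}a_{\mathbf i'}|$ over all bad pairs satisfies
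$$
b\ll M^{3l/2}\,T.\tag{7}
$$

Let $w_C$ be the sum of $|a_{\mathbf i}|$ over $\mathbf y_{\mathbf i}\in C$. Let $b_C$ be the part of $b$ coming from pairs with $\mathbf y_{\mathbf i},\mathbf y_{\mathbf i'}\in C$. From (5) and (6) we get
$$
\sum_C\sum_{|t|\leqslant T}|\Sigma_C(t)|\ll T\sum_C\bigl(w_CT^{-\sigma}+b_C^{1/2}\bigr)\leqslant T\bigl(M^lT^{-\sigma}+(Kb)^{1/2}\bigr).
$$
By (7) and the choice of $l$,
$$
(Kb)^{1/2}\ll M^l\,T^{(3A+4)/2}M^{-l/4}\leqslant M^l\,T^{(3A+4)/2-\eta l/4}\leqslant M^l/T .
$$
Now (4) implies $\sum_{|t|\leqslant T}|\Sigma(t)|^l\ll M^lT^{1-\sigma}$. Hölder's inequality proves the lemma with $\delta=\sigma/l$. $\square$

## § 4. Estimate of the sum $W$.

Let $(m,n)=1$. The root modulo $mn$ which corresponds to $\mu\in\mathcal R(m)$ and $\nu\in\mathcal R(n)$ is $\nu+nw$, where $w\equiv(\mu-\nu)\bar n\pmod m$. Hence
$$
S(h;mn)=\sum_{\nu\in\mathcal R(n)}\ \sum_{\mu\in\mathcal R(m)}e\Bigl(\frac{h(\mu-\nu)\bar n}m+\frac{h\nu}{mn}\Bigr).\tag{8}
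$$
For use in § 6, we estimate a more general sum than $W$.

**Proposition 1.** *Let $\eta,A,M,N,h$ be as in Theorem 1, and let $(m_i,a_i)$ be a normalized family. For each $i$, let $y_i\in[0,1]$, and let $u_i,v_i$ be integers such that every common prime factor of $u_i$ and $m_i$ divides $h$. Then, for some $\delta=\delta(d,\eta,A)>0$,*
$$
\sum_{n\leqslant N}\ \sum_{\nu\in\mathcal R(n)}\ \max_{|z|\leqslant N^A}\Bigl|\sum_{i:\ (m_i,n)=1}a_i\,e\Bigl(\frac{(u_i\nu+v_i)\bar n}{m_i}+zy_i\Bigr)\Bigr|\ll MN^{1-\delta}.
$$

**Proof.** The inner sum is at most $M$, so the terms with $n\leqslant N^{1-\eta/2}$ contribute $O(MN^{1-\eta/2})$. It is enough to bound the contribution $W_1$ of the terms with $N_1/2<n\leqslant N_1$, where $N^{1-\eta/2}\leqslant N_1\leqslant N$. Put $T=\lceil N_1^{1/d}\rceil$. Then
$$
T^d\ll N_1,\qquad T\geqslant N^{1/(2d)},\qquad T^\eta\leqslant M\leqslant T^{1-\eta}.
$$
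The last inequality holds because $(1-\eta)(1-\eta/2)/d\geqslant1/d-\eta$.

First we parametrize the pairs $(n,\nu)$. For prime $n$, this parametrization is Lemma 3.1 of Lee [13].

Let $\theta$ be a root of the monic irreducible polynomial $f_d^{\,d-1}f(X/f_d)$. For $\nu\in\mathcal R(n)$ there is a ring homomorphism $\pi:\mathbb Z[\theta]\to\mathbb Z/n\mathbb Z$ with $\pi(\theta)=f_d\nu$. Since $(T+1)^d>n$, two of the elements $\sum_{s<d}c_s\theta^s$ with $0\leqslant c_s\leqslant T$ have the same image. Their difference provides an integer $t$ and an element
$$
\omega=c_1\theta+\dots+c_{d-1}\theta^{d-1},\qquad |t|,|c_s|\leqslant T,\qquad \omega\neq t,\qquad \pi(\omega)=t.
$$
Let $F=F_\omega\in\mathbb Z[X]$ be the characteristic polynomial of multiplication by $\omega$ on $\mathbb Z[\theta]$. Applying $\pi$ to $F(\omega)=0$, we find $n\mid F(t)$. Also, $F(t)$ is the norm of $t-\omega$, so $0<|F(t)|\ll T^d\ll n$. Thus
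$$
F(t)=kn,\qquad 0<|k|\ll1 .
$$
We fix one triple $(\omega,k,t)$ for each pair $(n,\nu)$. A triple determines $n$, so it is attached to $O(N^\varepsilon)$ pairs.

Let $D=D(\omega)$ be the determinant of $1,\omega,\dots,\omega^{d-1}$ in the basis $1,\theta,\dots,\theta^{d-1}$. It is a polynomial in $c_1,\dots,c_{d-1}$ which equals $1$ at $\omega=\theta$. Hence it vanishes for only $O(T^{d-2})$ of our elements $\omega$. These contribute $O(MT^{d-1}N^\varepsilon)$ to $W_1$.

Let $D\neq0$. By Cramer's rule, $D\theta=G(\omega)$ for a polynomial $G=G_\omega\in\mathbb Z[X]$ of degree less than $d$. Both $D$ and the coefficients of $G$ are $O(T^{d(d-1)/2})$. Put $q=f_dD$. Applying $\pi$, we obtain
$$
q\nu=G(t)+jn,\qquad j\in\mathbb Z,\qquad j\ll T^{d^2}.\tag{9}
$$
Note that $G$ is non-constant modulo every prime $p\nmid q$. Otherwise $D\theta$ would lie in $\mathbb Z+p\mathbb Z[\theta]$, which forces $p\mid D$.

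Now fix $\omega$, $k$, and the residue $t_0$ of $t$ modulo $|k|$, with $0\leqslant t_0<|k|$. Then $k\mid F(t_0)$ and $t=t_0+k\tau$ with $|\tau|\leqslant T$. Moreover,
$$
n=V(\tau),\qquad V(X)=k^{-1}F(t_0+kX)\in\mathbb Z[X].
$$
The leading coefficient of $V$ is $k^{d-1}$.

Write $m_i=m_i'm_i''$, where $m_i'$ is composed of primes dividing $q$ and $(m_i'',q)=1$. By Lemma 4, $m_i'$ takes $O(N^\varepsilon)$ values. We split the sum over $i$ accordingly and consider one value $m_i'=m'$. We may assume that $(n,m')=1$, since otherwise this part of the sum is empty. Define integers $j'$, $\alpha_i$, $\beta_i$ by
$$
j'\equiv\nu\bar n\pmod{m'},\qquad 0\leqslant j'<m',
$$
$$
\alpha_i\equiv0,\quad \beta_i\equiv1\pmod{m'},\qquad\quad \alpha_i\equiv\bar q,\quad \beta_i\equiv0\pmod{m_i''}.
$$
If $(n,m_i)=1$, then (9) shows that
$$
\nu\bar n\equiv\alpha_i\bigl(G(t)\bar n+j\bigr)+\beta_ij'\pmod{m_i},
$$
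as one checks separately modulo $m'$ and modulo $m_i''$. Consequently,
$$
\frac{(u_i\nu+v_i)\bar n}{m_i}+zy_i\equiv\frac{U_i(\tau)\overline{V(\tau)}}{m_i}+\mathbf z\cdot\mathbf y_i\pmod 1,\tag{10}
$$
where
$$
U_i(X)=u_i\alpha_iG(t_0+kX)+v_i,\qquad \mathbf z=(j,j',z),\qquad 
\mathbf y_i=\Bigl(\Bigl\{\frac{u_i\alpha_i}{m_i}\Bigr\},\Bigl\{\frac{u_i\beta_i}{m_i}\Bigr\},y_i\Bigr).
$$
Here $\mathbf z$ does not depend on $i$, while $U_i$ and $\mathbf y_i$ do not depend on $\tau$ or $\nu$.

Put $Q=|qkh|$. If $p\mid m_i$ and $p\nmid Q$, then $p\mid m_i''$ and $p\nmid ku_i\alpha_i$. So $U_i$ is non-constant modulo $p$. Further, $Q$ and the coordinates of $\mathbf z$ are at most $T^{A_1}$ in absolute value, where $A_1=2dA+d^2+1$. Thus Lemma 6 applies to the sum over $\tau$, with $\delta_1=\delta(\eta,A_1)$, and bounds it by $O(MT^{1-\delta_1})$.

There are $O(T^{d-1})$ choices of $(\omega,k,t_0)$ and $O(N^\varepsilon)$ choices of $m'$. Each $\tau$ corresponds to $O(N^\varepsilon)$ pairs $(n,\nu)$. Therefore
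$$
W_1\ll MT^{d-\delta_1}N^{2\varepsilon}\ll MN_1N^{2\varepsilon-\delta_1/(2d)}.
$$
Summing over dyadic values of $N_1$, we arrive at the proposition. $\square$

To deduce Theorem 1, we insert (8) into $W$ and move the sum over $\nu$ outside the maximum. Then we apply Proposition 1, with $A+1$ in place of $A$, to the indices $i=(m,\mu)$, $\mu\in\mathcal R(m)$. We take
$$
m_i=m,\qquad u_i=-h,\qquad v_i=h\mu,\qquad y_i=\frac1m,\qquad a_i=\frac{a_m}{\max_{k\leqslant M}\rho(k)},
$$
and replace $z$ by $z+h\nu/n$. The normalization costs a factor $O(N^\varepsilon)$. Theorem 1 follows. $\square$

## § 5. Bilinear forms with the remainders $E(x;n)$.

Let $\delta_1$ be the exponent in Theorem 1 for $\eta=1/(d(d+1))$ and $A=3$. We prove Theorem 2 with
$$
\delta=\min\Bigl(\frac{\delta_1}{30},\frac1{10(d+2)}\Bigr).
$$
Put $L=x^{6\delta}$ and $H=\lceil x^{9\delta}\rceil$.

Given $m$ and $n$, write $m=gm_1$, where $g$ is composed of primes dividing $n$ and $(m_1,n)=1$. Let $g^*$ be the product of the distinct prime factors of $g$, so that $g^*\mid n$. The series $\sum_g g^{-1/2}/g^*$ converges. Hence the number of pairs $(m,n)$ with $g>L$ is at most
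$$
\sum_{g>L}\frac Mg\cdot\frac N{g^*}\ll MNL^{-1/2}=x^{1-2\delta}.
$$
Since $|E(x;mn)|\leqslant\rho(mn)$, these pairs contribute $O(x^{1-2\delta+\varepsilon})$.

Now fix $g\leqslant L$ and put $n_1=gn$. The corresponding part of the sum has the form
$$
\Sigma_g=\sum_{n_1\leqslant N_1}b'_{n_1}\sum_{\substack{m_1\leqslant M\\ (m_1,n_1)=1}}a'_{m_1}E(x;m_1n_1),\qquad N_1=LN.
$$
The coefficients are bounded by $1$, and at most $N$ of the $b'_{n_1}$ are non-zero. We have $x^{(d+1)/(d+2)}\leqslant N_1\leqslant x$, and therefore $N_1^\eta\leqslant M\leqslant N_1^{1/d-\eta}$.

Counting the integers in each residue class, we get
$$
E(x;k)=\sum_{\nu\in\mathcal R(k)}\Bigl(\psi\Bigl(\frac{x-\nu}k\Bigr)-\psi\Bigl(-\frac\nu k\Bigr)\Bigr).
$$
Apply part 1) of Lemma 2 to both terms. The frequency $h=0$ of the majorant contributes $O(MNx^\varepsilon/H)$ to $\Sigma_g$. Each other frequency, in the main polynomial or in the majorant, leads to sums
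$$
\sum_{n_1\leqslant N_1}\Bigl|\sum_{\substack{m_1\leqslant M\\ (m_1,n_1)=1}}a''_{m_1}S(-h;m_1n_1)\,e\Bigl(\frac{hy}{m_1n_1}\Bigr)\Bigr|,\qquad y\in\{0,x\},
$$
where $a''=a'$ or $a''=|a'|$. Since $|hy|\leqslant Hx\leqslant N_1^3$, Theorem 1 bounds each of them by $O(MN_1^{1-\delta_1})$. Thus
$$
\sum_{g\leqslant L}|\Sigma_g|\ll L\Bigl(\frac{MNx^\varepsilon}H+MN_1^{1-\delta_1}\ln x\Bigr)\ll x^{1-2\delta+\varepsilon}+x^{1+13\delta-\delta_1/2}\ln x\ll x^{1-\delta}.
$$
This proves Theorem 2. $\square$

For the Corollary, we use Lemma 3 with the same $M$ and $N$. For fixed $\varepsilon$, Theorem 2 gives $B^\pm\ll x^{1-\delta}$. By Lemma 1 and Mertens' theorem, $\mathcal V(Y)\sim e^{-\gamma}\mathfrak S/\ln Y$.

First take $Y=x^{(1+\delta)/2}$, so that $u=2$. Letting $x\to+\infty$ and then $\varepsilon\to0$, we obtain
$$
J(x,Y)\leqslant\Bigl(\frac2{1+\delta}+o(1)\Bigr)\mathfrak S\,\frac x{\ln x}.
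$$
Only $O(Y)$ values of $s$ give a prime $f(s)<Y$, so the first assertion follows.

Next take $Y=x^{1/2+\delta/4}$. Then $u=2+2\delta/(2+\delta)$ and $\ln(u-1)>0$. For a sufficiently small fixed $\varepsilon$, the lower bound of Lemma 3 gives $J(x,Y)\gg x/\ln x$. $\square$

## § 6. Moduli with a small prime factor.

For Theorem 3, the short variable must be allowed to be as small as a power of $\ln N$. We achieve this by multiplying several short sums together.

**Proposition 2.** *There exists $\kappa=\kappa(d)\in(0,1/(10d)]$ such that, for $(\ln N)^{2/\kappa}\leqslant P\leqslant N^\kappa$ and $0<|h|\leqslant N^2$,*
$$
\sum_{n\leqslant N}\ \max_{Y\leqslant2P}\Bigl|\sum_{\substack{P<p\leqslant Y\\ p\nmid n}}S(h;pn)\Bigr|\ll NP^{1-\kappa}.
$$

**Proof.** Let $\delta_0$ be the exponent in Proposition 1 for $\eta=1/(4d)$ and $A=2$. Put
$$
\kappa=\min\Bigl(\frac{\delta_0}4,\frac1{10d}\Bigr),\qquad l=\Bigl\lfloor\frac{\ln N}{2d\ln(2P)}\Bigr\rfloor,\qquad M=(2P)^l.
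$$
Then $N^{1/(4d)}\leqslant M\leqslant N^{1/(2d)}$ and $4l\leqslant\ln N\leqslant P^{\kappa/2}$.

For $n\leqslant N$ and $\nu\in\mathcal R(n)$, put $\xi_p(n,\nu)=0$ if $p\mid n$, and
$$
\xi_p(n,\nu)=\frac1d\sum_{\mu\in\mathcal R(p)}e\Bigl(\frac{h(\mu-\nu)\bar n}p+\frac{h\nu}{pn}\Bigr)\quad\text{if }p\nmid n.
$$
Then $|\xi_p|\leqslant1$. By (8), $S(h;pn)=d\sum_\nu\xi_p(n,\nu)$ for $p\nmid n$.

Fix $Y\leqslant2P$, and let $\mathcal Q$ be the set of primes in $(P,Y]$, so that $\#\mathcal Q\leqslant P$. Put $\Xi=\sum_{p\in\mathcal Q}\xi_p$. Denote by $\mathcal B$ the set of pairs $(n,\nu)$ for which $|\Xi|>P^{1-\kappa}$. We claim that
$$
\#\mathcal B\ll N^{1-3\kappa}.\tag{11}
$$

Distribute the primes of $\mathcal Q$ independently and uniformly at random among $l$ classes $\mathcal Q_1,\dots,\mathcal Q_l$. Let $\Xi_s$ be the sum of $\xi_p$ over $\mathcal Q_s$. For a fixed pair in $\mathcal B$, the variable $\Xi_s$ has mean $\Xi/l$ and variance at most $P/l$. By Chebyshev's inequality, the probability that $|\Xi_s|<|\Xi|/(2l)$ for some $s$ is at most
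$$
\frac{4l^2P}{|\Xi|^2}\leqslant P^{3\kappa-1}\leqslant\frac12 .
$$
So there is a single partition of $\mathcal Q$ such that
$$
|\Xi_1\cdots\Xi_l|\geqslant\Bigl(\frac{P^{1-\kappa}}{2l}\Bigr)^l\tag{12}
$$
for at least half of the pairs in $\mathcal B$. We fix this partition.

When expanded, the product $\Xi_1\cdots\Xi_l$ is an inner sum of the type in Proposition 1. Its indices are the tuples $i=(p_s,\mu_s)_{s\leqslant l}$ with $p_s\in\mathcal Q_s$ and $\mu_s\in\mathcal R(p_s)$, and
$$
m_i=p_1\cdots p_l,\qquad a_i=d^{-l},\qquad u_i=-h\sum_s\frac{m_i}{p_s},\qquad v_i=h\sum_s\frac{\mu_sm_i}{p_s},
$$
$$
y_i=\sum_s\frac1{p_s}\in[0,1],\qquad z=\frac{h\nu}n.
$$
The classes are disjoint, so $m_i$ determines $p_1,\dots,p_l$. As $\rho(p)\leqslant d$, the family is normalized. If $p_s\mid u_i$, then $p_s\mid h$. Thus Proposition 1 and (12) give
$$
\#\mathcal B\cdot\Bigl(\frac{P^{1-\kappa}}{2l}\Bigr)^l\ll(2P)^lN^{1-\delta_0}.
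$$
Since $(4lP^\kappa)^l\leqslant P^{2\kappa l}\leqslant N^\kappa$, this proves (11).

As $Y$ varies, there are at most $P\leqslant N^\kappa$ non-empty sets $\mathcal Q$. Hence, for all but $O(N^{1-2\kappa})$ pairs $(n,\nu)$, the bound $|\Xi|\leqslant P^{1-\kappa}$ holds for every $Y$. There are $O(N)$ pairs in all, and $|\Xi|\leqslant P$ always. So the sum in the proposition is $\ll NP^{1-\kappa}+N^{1-2\kappa}P\ll NP^{1-\kappa}$. $\square$

We now prove Theorem 3. Put $y=(\ln x)^{3/\kappa}$ and $w=x^{\kappa/2}$. Let $\omega^*(k)$ be the number of primes $y<p\leqslant w$ with $p\,\|\,k$. Call $k$ *regular* if $\omega^*(k)\geqslant1$. We use a variant of Ramaré's identity (compare [15]): the sum
$$
\sum_{\substack{k=pn\\ y<p\leqslant w,\ p\nmid n}}\frac1{\omega^*(n)+1}
$$
equals $1$ if $k$ is regular and $0$ otherwise.

Let $\mathcal K$ be either of the two sets in the theorem. If $p\nmid n$, the condition $pn\in\mathcal K$ depends only on $n$. Indeed, it is void in case (a), and it says that $n$ is prime in case (b). Therefore
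$$
\Bigl|\sum_{\substack{k\in\mathcal K,\ k\leqslant x\\ k\text{ regular}}}S(h;k)\Bigr|\leqslant\sum_{n\leqslant x}\Bigl|\sum_{\substack{y<p\leqslant\min(w,\,x/n)\\ p\nmid n}}S(h;pn)\Bigr|.
$$
Split the primes into intervals $(P,2P]$ with $P=2^jy<w$. For each of them we have $n\leqslant N=x/P$, and $N\geqslant\sqrt x$. So Proposition 2 applies for $0<|h|\leqslant x$, and it gives
$$
\sum_{\substack{k\in\mathcal K,\ k\leqslant x\\ k\text{ regular}}}S(h;k)\ll x\sum_PP^{-\kappa}\ll xy^{-\kappa}=\frac x{(\ln x)^3}.\tag{13}
$$
Apply part 2) of Lemma 2, with $H=\lfloor(\ln x)^2\rfloor$, to the fractions with regular denominators in $\mathcal K$. There are $O(x)$ such fractions, so we obtain
$$
Z_{\mathcal K}(x;I)-|I|Z_{\mathcal K}(x)\ll\frac x{(\ln x)^2}+Z^*,\qquad 
Z^*=\sum_{\substack{k\in\mathcal K,\ k\leqslant x\\ \omega^*(k)=0}}\rho(k).\tag{14}
$$

In case (a), note that the indicator of the condition $\omega^*(k)=0$ is multiplicative. By Lemma 1,
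$$
Z^*\ll\frac x{\ln x}\exp\Bigl(\sum_{p\leqslant y}\frac{\rho(p)}p+\sum_{w<p\leqslant x}\frac{\rho(p)}p\Bigr)\ll\frac{x\ln y}{\ln x}\ll\frac{x\ln\ln x}{\ln x}.
$$
Together with (13) and (14), this proves both relations in (a).

In case (b), let $k=p_1p_2$ with $p_1<p_2$ and $\omega^*(k)=0$. Then $p_1\leqslant y$ or $w<p_1\leqslant\sqrt x$. Hence
$$
Z^*\ll\frac x{\ln x}\Bigl(\sum_{p\leqslant y}\frac1p+\sum_{w<p\leqslant\sqrt x}\frac1p\Bigr)\ll\frac{x\ln\ln\ln x}{\ln x}.
$$
On the other hand, Lemma 1 gives
$$
Z_{\mathcal K}(x)\geqslant\sum_{p_1\leqslant x^{1/3}}\rho(p_1)\sum_{x^{1/3}<p_2\leqslant x/p_1}\rho(p_2)\gg\frac{x\ln\ln x}{\ln x}.
$$
Dividing (14) by $Z_{\mathcal K}(x)$, we obtain (b). This completes the proof of Theorem 3. $\square$
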